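\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vect}{\operatorname{Vec}}
\newcommand{\ad}{\mathrm{ad}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\begin{document}
\title[Fibonacci and Haagerup Categories of Type ADE]{Invariants of
Three-Manifolds From Fibonacci and Haagerup Categories of Type ADE}
\author{Claude}
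\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fibonacci category, the Haagerup category and the other
Haagerup-Izumi categories of odd order are shown to be the rank one
members of families of unitary fusion categories indexed by the
simply-laced Dynkin diagrams. The fusion rings are Hecke and
Yokonuma-Hecke algebras in their standard bases. In the Fibonacci case
the construction is exhaustive: unitary fusion categories generated by
objects satisfying $\rho\otimes\rho\cong\one\oplus\rho$ are classified by
ADE diagrams. For connected diagrams of rank at least two their
Drinfel'd centers are simple modular categories. With finitely many
exceptions, the three-manifold invariants of these centers differ from
those of every Chern-Simons theory with compact gauge group.
\end{abstract}
\maketitle

\section*{Introduction}

Two questions lie behind this article. The first asks how much of
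three-dimensional quantum topology is accounted for by gauge theory.
Reshetikhin and Turaev \cite{RT91} obtain a three-manifold invariant from
every modular category, and Sawin \cite{Sawin02} obtains one from every
ribbon $*$-category with finitely many simple objects, provided spin
structures are allowed. The examples in \cite{Sawin02} come from
Chern-Simons theory and from finite-dimensional Hopf algebras, and it has
been asked since Moore and Seiberg \cite{MS89} what other sources there
are. The best known answers come from subfactors: a few isolated examples
\cite{AH99,BMPS12}, and the quadratic categories modeled on Haagerup's
\cite{Izumi01,EG11}. (An infinite family of quadratic categories has been
announced by Radchenko and Wheeler \cite{RW26}.) A quadratic category has
just one noninvertible simple object up to translation by invertible
ones, and in this respect resembles a group of rank one. One would like
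an analogue for these categories of the passage from $\mathfrak{sl}_2$ to
a general root system.

The second question concerns the smallest quadratic category. Call an
object $\rho$ of a unitary tensor category a \emph{Fibonacci object} if
$\rho\otimes\rho\cong\one\oplus\rho$. Which categories are generated by
such objects? For one generator there is only the Fibonacci category
\cite{Ostrik03}. The case of two, a relative of a question of Bisch and
Haagerup on composed subfactors, was settled by Liu \cite{Liu15}; see
also Izumi, Morrison and Penneys \cite{IMP16}. Two distinct Fibonacci
objects commute, satisfy the braid relation, or are free. This leaves
open which configurations of three or more objects exist, and what
further relations they can satisfy.

We treat both questions by one construction. It takes a Haagerup-Izumi
category $\cH$, with group of invertible objects $G$, and a simply-laced
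Weyl group $W$, with root lattice $Q$. It produces a unitary fusion
category $\cH_W$ whose simple objects are indexed by
$(G\otimes Q)\rtimes W$, and which contains a copy of $\cH$ for each node
of the Dynkin diagram. As far as we know, the only connected cases
previously constructed are those of rank one and the Fibonacci category
of type $A_2$.

Section 1 constructs the categories $\cH_W$. Section 2 proves the ADE
classification of categories generated by Fibonacci objects. Section 3
studies the resulting modular categories and compares their invariants
with Chern-Simons theory. We now describe each section more fully.

\subsection*{Haagerup-Izumi categories of higher rank}

The standard proof that a Hecke algebra has a basis indexed by $W$ never
checks associativity. It defines left and right multiplication by the
generators on a vector space with that basis, and observes that they
commute \cite[Chapter 7]{Humphreys90}. We do the same with a category in
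place of the vector space. The commutation of a left generator with a
right generator is now a piece of data, a biunitary connection in the
sense of Ocneanu \cite{Ocneanu88}, and the associator of $\cH$ supplies
it. As in Asaeda and Haagerup \cite{AH99}, existence comes down to an
isomorphism between two products of connections. Here the isomorphism is
the braid relation. It reduces to a computation in the symmetric group
$S_3$, where it follows from unitarity and one symmetry of the
$6j$-symbols of $\cH$. The result is Theorem \ref{th:exist}.

\subsection*{Categories generated by Fibonacci objects}

A set of Fibonacci objects has a Coxeter matrix, which records the first
length at which two alternating products agree. We show that there are
never any other relations, so that the fusion ring is the Hecke algebra
of this matrix. We then show that the fusion ring determines the
category. Together with Section 1 and Liu's theorem on pairs, this gives
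Theorem \ref{th:class}: the unitary fusion categories generated by
Fibonacci objects correspond bijectively to disjoint unions of the
diagrams $A_n$, $D_n$, $E_6$, $E_7$ and $E_8$.

\subsection*{The three-manifold invariants}

Each $\cH_W$ has a Turaev-Viro invariant, which is the Reshetikhin-Turaev
invariant of its center. In the Fibonacci case all quantum dimensions in
the center lie in $\Q(\sqrt5)$, while any given prime divides the global
dimension once the rank is large. Chern-Simons theory cannot do both of
these things, and Theorem \ref{th:CS} shows that the invariants already
differ on products of a surface with a circle. Teleman \cite{Teleman}
excludes the Haagerup theory itself by the arithmetic of its dimension,
and the fields of dimensions of quantum group categories are studied by
Gannon and Schopieray \cite{GS24}. Our argument is in the same spirit.

\section{Haagerup-Izumi Categories of Higher Rank}

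\subsection{Rank one}

A \emph{unitary tensor category} is a semisimple rigid $C^*$-tensor
category with simple unit. It is a fusion category if it has finitely
many simple objects. We write $XY$ for $X\otimes Y$, $d(X)$ for the
quantum dimension, and $\dim\cC$ for the sum of $d(X)^2$ over the simple
objects. Throughout, $\varphi=(1+\sqrt5)/2$.

Let $G$ be an abelian group of odd order and let $d>0$ satisfy
$d^2=1+|G|d$.

\begin{defn}\label{df:HI}
A \emph{Haagerup-Izumi category} for $G$ is a unitary fusion category
$\cH$ with simple objects $g$ and $g\rho$ for $g\in G$, where the objects
$g$ multiply as in $G$ and
$$\rho g=(-g)\rho,\qquad \rho\rho=\one\oplus\bigoplus_{g\in G}g\rho,$$
and whose associator $(ab)c\to a(bc)$ has the following form in suitable
orthonormal bases.
\begin{enumerate}
\item[(H1)] Its coefficients are $1$ if $a$, $b$ or $c$ is invertible.
\item[(H2)] On each invertible summand of $\rho\rho\rho$ it is $1$.
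\item[(H3)] On the summand $j\rho$ of $\rho\rho\rho$, the coefficient
from the channel $e\rho$ to the channel $f\rho$ is $F_j(e,f)=A(e+f,j)$,
for a function $A$ satisfying
\begin{equation}\label{eq:sym}
\overline{A(g,j)}=A(g-j,-j).
\end{equation}
For $j=0$ there is also the channel $\one$, denoted $*$, with
$F_0(*,*)=d^{-1}$ and $F_0(*,f)=F_0(e,*)=d^{-1/2}$.
\end{enumerate}
\end{defn}

For $G=0$ we have $d=\varphi$ and $A(0,0)=-\varphi^{-1}$, and this is the
Fibonacci category $\cF$. The case $G=\Z/3$ is the Haagerup category.
Izumi \cite{Izumi01} constructs examples for $\Z/3$ and $\Z/5$, and Evans
and Gannon \cite{EG11} for $\Z/7$ and $\Z/9$. They realize $g$ and $\rho$
as endomorphisms of the Cuntz algebra on isometries $v$ and $v_h$, with
$g(v)=v$, $g(v_h)=v_{h+2g}$ and
\begin{align*}
\rho(v)&=d^{-1}v+d^{-1/2}\sum_h v_hv_h,\\
\rho(v_f)&=d^{-1/2}vv_{-f}^*+v_{-f}vv^*
 +\sum_{h,k}A(h+f,k+f)\,v_hv_{f+h+k}v_k^*,
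\end{align*}
where $\overline{A(h,g)}=A(g,h)=A(h-g,-g)$. (Izumi's equations allow a
further cube root of unity, which is $1$ in these examples.) The
isometries and their translates give the bases of Definition
\ref{df:HI}, up to conjugating $A$.

The pentagon equation with one invertible label, together with (H1),
shows that the associator is \emph{translation invariant}. That is, its
coefficients are unchanged if an invertible object is inserted at the far
left or far right, or is moved from one factor to its neighbor, the
channels being relabeled accordingly.

\subsection{Commuting left and right actions}

Let $(W,S)$ be a Coxeter system with $S$ finite and
$m_{st}\in\{2,3,\infty\}$ for $s\ne t$. Let $\ell$ be the length function.
Let $Q$ be the lattice with basis $\alpha_s$, $s\in S$, where
$(\alpha_s,\alpha_s)=2$ and $(\alpha_s,\alpha_t)=0,-1,-2$ in the three
cases. We use the following standard facts \cite{Humphreys90,GP00}.
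\begin{enumerate}
\item[(C1)] Let $s,u\in S$ and let $w$ be shortest in
$\langle s\rangle w\langle u\rangle$. Either $w,sw,wu,swu$ are distinct and
$\ell(swu)=\ell(w)+2$, or $sw=wu$ and $w\alpha_u=\alpha_s$. We call the
double coset a \emph{square} or a \emph{bigon} accordingly.
\item[(C2)] If $w$ is shortest in $\langle s,t\rangle w$ and $u\in S$,
then either $wu$ is shortest in $\langle s,t\rangle wu$, or $wu=u'w$ with
$u'\in\{s,t\}$.
\item[(C3)] Any two reduced words for an element are connected by braid
moves.
\end{enumerate}

Put $T=G\otimes Q$ and $N=T\rtimes W$, and write elements of $N$ as
$[\tau]w$. Since $|G|$ is odd, $T=G\alpha_s\oplus K_s$, where
$K_s=\{\tau:(\tau,\alpha_s)=0\}$. Define
$$\cL_s=\cH\boxtimes\Vect_{K_s},$$
and label its simple objects by the subgroup
$N_s=T\rtimes\langle s\rangle$. The object $g\boxtimes\tau$ gets the label
$[g\alpha_s+\tau]$, and $g\rho\boxtimes\tau$ gets the label
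$[g\alpha_s+\tau]s$. We write $\rho_s$ for the object labeled $s$.

Let $\cM$ be the semisimple $C^*$-category with one simple object for
each element of $N$. Call $[\tau]w$ \emph{short} for $s$ on the left if
$\ell(sw)>\ell(w)$, and \emph{long} otherwise, and similarly on the
right. If $n$ is short, the bijection $x\mapsto xn$ from $N_s$ to $N_sn$
makes the span of $N_sn$ a copy of the regular left $\cL_s$-module. By
translation invariance this structure does not depend on which short $n$
is chosen in the coset. Thus $\cM$ is a left $\cL_s$-module category for
each $s$, and in the same way a right $\cL_u$-module category for each
$u$. Explicitly,
\begin{equation}\label{eq:action}
\rho_s\otimes n=\begin{cases} sn& n\text{ short},\\
sn\oplus\bigoplus_{g\in G}[g\alpha_s]n& n\text{ long}.\end{cases}
\end{equation}
Each summand has the form $\xi n$, and we call $\xi$ its
\emph{multiplier}. Written in terms of multipliers, the left module
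structure at $n$ depends only on whether $n$ is short or long.

\begin{lem}\label{lm:bimodule}
For all $s,u\in S$, these actions extend to a unitary
$(\cL_s,\cL_u)$-bimodule structure on $\cM$.
\end{lem}

\begin{proof}
We work on one double coset $N_swN_u$, with $w$ as in (C1).

For a bigon, conjugation by $w$ takes $u$ to $s$, $g\alpha_u$ to
$g\alpha_s$ and $K_u$ to $K_s$. It therefore identifies $\cL_u$ with
$\cL_s$. The bijection $x\mapsto xw$ then identifies both actions with
those on the regular $\cL_s$-bimodule, and we use the associator of that
bimodule.

For a square, define the associator $(a\otimes n)\otimes b\to
a\otimes(n\otimes b)$ to send the channel $n\to\xi n\to\xi n\eta$ to the
channel $n\to n\eta\to\xi n\eta$ with coefficient $1$. In a square, right
multiplication by $\eta\in N_u$ does not affect whether $n$ is short on
the left, so it preserves the left module structure. This is one of the
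two bimodule pentagons, and the other is its mirror image.
\end{proof}

We need this associator explicitly for $a=\rho_s$ and $b=\rho_u$. A
\emph{left step} goes from $n$ to a summand of $\rho_s\otimes n$. It has
type $U$ (up), $D$ (down) or $L$ (level) according to its effect on
length. A \emph{right step} is defined likewise. A level step on either
side goes from $n$ to $[\tau]n$ for some $\tau$, its \emph{displacement}.
The associator takes a left step followed by a right step to a
combination of right steps followed by left steps, with the same
endpoints, by the following rules.
\begin{enumerate}
\item[(R1)] In a square the two steps pass each other, keeping their
types and multipliers. The coefficient is $1$.
\item[(R2)] In a bigon, if the endpoints are not both long, there is one
path of each kind. The two have the same sequence of types, namely $UD$,
$UL$ or $LD$. The coefficient is $1$.
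\item[(R3)] In a bigon with long endpoints $n=[\tau]y$ and
$[i\alpha_s]n$, put $\kappa=(\tau,\alpha_s)$. Index the paths $LL$ by
their first displacement, $g\alpha_s$ before and $f\alpha_s$ after. The
coefficient is
$$F_{i+\kappa}(g+\kappa,f)=A(f+g+\kappa,\,i+\kappa).$$
If $i+\kappa=0$ there is also a path $DU$, which is the channel $*$ of
$F_0$.
\end{enumerate}
Rule (R2) is (H1) and (H2). For (R3), note that the $\cH$-component of
$n$ is $c\rho$ with $2c=\kappa$. The two channels are $(c+g)\rho$ and
$(c+f)\rho$, and the endpoint is $(c+i)\rho$. Now apply translation
invariance to $\rho\,(c\rho)\,\rho=(-c)\rho\rho\rho$.

Let $\cE$ be the following monoidal $*$-category. An object is an
additive $*$-functor $\cM\to\cM$, equipped with a unitary right
$\cL_u$-module structure for every $u\in S$. A morphism is a natural
transformation compatible with all of these structures. The tensor
product is composition. By Lemma \ref{lm:bimodule}, left multiplication
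gives a monoidal $*$-functor $\cL_s\to\cE$ for each $s$. The image of
$[\tau]$ is translation by $\tau$, with all coefficients $1$, so it does
not depend on $s$. We keep the names $[\tau]$ and $\rho_s$ for the images.

\subsection{The braid relations}

For a word $I$ in $S$, let $\rho_I$ be the corresponding product of the
$\rho_s$. The object $\rho_I(n)$ is a direct sum indexed by left paths
from $n$. The right module structure of $\rho_I$ is computed by appending
a right step to such a path and moving it to the front with (R1)--(R3).

\begin{prop}\label{pr:braid}
If $m_{st}<\infty$, and $I,I'$ are the two alternating words in $s,t$ of
length $m_{st}$, then $\rho_I\cong\rho_{I'}$ in $\cE$.
\end{prop}

\begin{proof}
Let $W_0=\langle s,t\rangle$, with longest element $w_0$.

\emph{Reduction to rank two.} The image in $W$ of an element $n\in N$ is
uniquely $xw$, with $x\in W_0$ and $w$ shortest in $W_0w$. Call $x$ the
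\emph{position} of $n$. Record a left path along $I$ or $I'$ by its
sequence of multipliers. The sequences which occur depend only on the
position of the starting point. Hence a family of isomorphisms
$$\beta_x:\rho_I(x)\to\rho_{I'}(x),\qquad x\in W_0,$$
extends to a natural isomorphism $\beta$ on $\cM$, by using the matrix of
$\beta_x$ at every $n$ of position $x$. This $\beta$ is compatible with
the right action of $T$.

We must arrange that it is compatible with each right $\rho_u$. Consider
steps starting in $TW_0w$. In the first case of (C2) only squares occur.
The right step then passes the left path without changing its multipliers
or the position of its starting point, so there is nothing to check. In
the second case $wu=u'w$, and right multiplication by $w^{-1}$ carries
the rules for $u$ on $TW_0w$ to the rules for $u'$ on $TW_0$. So we may
assume $w=1$ and $u\in\{s,t\}$.

The span of $TW_0$ is a sum of regular right $\cL_u$-modules, generated
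by the $x\in W_0$ with $\ell(xu)>\ell(x)$. On a regular module, a
transformation of module functors is freely determined by its value at
the generator. So the only condition is that, for these $x$, the module
structures carry $\beta_x\otimes1_{\rho_u}$ to $\beta_{xu}$.

We have $\rho_I(1)=w_0=\rho_{I'}(1)$, and we let $\beta_1$ be the
identity. Each $x\ne w_0$ has a unique reduced word, so the condition
defines $\beta_x$. It defines $\beta_{w_0}$ in two ways. For a reduced word
$J$ of $w_0$, let
$$\Phi_{I,J}:w_0\otimes\rho_J=\rho_I(1)\otimes\rho_J\longrightarrow\rho_I(w_0)$$
be the unitary given by the module structures. It takes right paths from
$w_0$ along $J$ to combinations of left paths from $w_0$ along $I$. If
$J,J'$ are the two reduced words, the two definitions of $\beta_{w_0}$
agree exactly when
$$\Psi_I=\Phi_{I,J}^{-1}\Phi_{I,J'}\quad\text{satisfies}\quad\Psi_I=\Psi_{I'}.$$

\emph{The case $m_{st}=2$.} Paths are determined by their endpoints. A
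bigon occurs only when a left letter meets the same right letter, and the
starting corner is then short. So all coefficients are $1$ and
$\Psi_I=\Psi_{I'}$.

\emph{The case $m_{st}=3$.} Let $I=J=sts$ and $I'=J'=tst$. For the pairs
of left and right letters $(s,s)$, $(t,t)$, $(s,t)$, $(t,s)$, the bigons
in $W_0$ are respectively
$$\{1,s\},\qquad\{1,t\},\qquad\{ts,w_0\},\qquad\{st,w_0\}.$$
Start with the left path $UUU$ from $1$ to $w_0$ along $I$, and move the
right steps through it one at a time. Each arrives at the front as a step
$U$. The table gives the left path obtained from each right path of
length one, two or three.
$$
\begin{array}{c|cc|cccc}
\text{right path}&D&L&DD&DL&LD&LL\\ \hline
\text{along }sts&DUU&LUU&DDU&DLU&LUD&LUL\\
\text{along }tst&UUD&UUL&UDD&ULD&UDL&ULL
\end{array}
$$
$$
\begin{array}{c|ccccc|cc}
\text{right path}&DDD&DDL&LDD&LDL&LLD&DLU&LLL\\ \hline
\text{along }sts&DDD&DDL&LDD&LLD&LDL&DLU&LLL\\
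\text{along }tst&DDD&LDD&DDL&LDL&LLD&\dagger&\dagger
\end{array}
$$
Rule (R3) is used only in the entries $\dagger$, and there only once,
when the third right step meets the third left step. All other
coefficients are $1$.

The first five types of path of length three end in the five cosets of
$T$ other than $Tw_0$. Such a path has at most two level steps, and these
contribute to the endpoint along different roots, which form a basis of
$\Z\alpha_s+\Z\alpha_t$. So the path is determined by its endpoint. At
these endpoints $\Psi_I=1$, and by symmetry $\Psi_{I'}=1$.

It remains to treat the endpoint $[i\alpha_s+k\alpha_t]w_0$. The paths
$LLL$ have the following displacements:
$$
\begin{array}{lll}
\text{left, along }sts:&f\alpha_s,\ k\alpha_t,\ (i-f)\alpha_s&(f\in G),\\
\text{right, along }sts:&f\alpha_t,\ i\alpha_s,\ (k-f)\alpha_t&(f\in G),\\
\text{right, along }tst:&g\alpha_s,\ k\alpha_t,\ (i-g)\alpha_s&(g\in G).
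\end{array}
$$
When $i=k$ there is in each case one more path, of type $DLU$, which we
denote $*$.

Under $\Phi_{I,J}$, the first right step makes the first left step level.
The displacement of that left step is $f\alpha_s$, since
$st\,\alpha_s=\alpha_t$, and afterwards it meets only squares. So
$\Phi_{I,J}$ sends $f$ to $f$ and $*$ to $*$.

Under $\Phi_{I,J'}$, the first two steps of the right path $g$ produce
the left path
$$ts\to w_0\to[k\alpha_t]w_0\to[g\alpha_s+k\alpha_t]w_0.$$
The third right step meets the last of these left steps in the situation
of (R3), with $\kappa=(k\alpha_t,\alpha_s)=-k$. If it emerges with
displacement $f\alpha_s$, it passes the second left step in a square and
then makes the first left step level, with displacement $f\alpha_s$. The
paths $*$ correspond on both sides to the channel $*$ of (R3). Therefore
the entry of $\Psi_I$ from $g$ to $f$ is
$$A(f+g-k,\ i-k),$$
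and when $i=k$ the entries involving $*$ are those of $F_0$.

Interchanging $s$ and $t$ turns $\Psi_I$ into
$\Phi_{I',J'}^{-1}\Phi_{I',J}=\Psi_{I'}^{-1}$, and interchanges $i$ and
$k$. By (\ref{eq:sym}), the entry of $\Psi_{I'}^{-1}$ from $f$ to $g$ is
$$A(f+g-i,\ k-i)=\overline{A(f+g-k,\ i-k)}.$$
The entries involving $*$ are real and symmetric. Hence
$\Psi_{I'}^{-1}=\Psi_I^*$, and since $\Psi_I$ is unitary,
$\Psi_{I'}=\Psi_I$.
\end{proof}

\subsection{The categories}

\begin{thm}\label{th:exist}
Let $\cH$ be a Haagerup-Izumi category for $G$, and let $(W,S)$ be a
Coxeter system of finite rank with all $m_{st}\in\{2,3,\infty\}$. There is
a unitary tensor category $\cH_W$ whose simple objects $[\tau]\rho_w$ are
indexed by $(G\otimes Q)\rtimes W$. The objects $[\tau]$ multiply as in
$G\otimes Q$, and the remaining fusion rules are determined by
\begin{gather*}
\rho_w[\tau]\cong[w\tau]\rho_w,\qquad
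\rho_s\rho_s\cong\one\oplus\bigoplus_{g\in G}[g\alpha_s]\rho_s,\\
\rho_x\rho_y\cong\rho_{xy}\quad\text{if }\ell(xy)=\ell(x)+\ell(y).
\end{gather*}
If $W$ is finite, with degrees $e_1,\dots,e_r$, then $\cH_W$ is a fusion
category and
\begin{equation}\label{eq:dim}
\dim\cH_W=|G|^r\prod_{i=1}^r\frac{d^{2e_i}-1}{d^2-1}.
\end{equation}
\end{thm}

\begin{proof}
Define $\rho_w\in\cE$ as the product along a reduced word for $w$. By
Proposition \ref{pr:braid} and (C3) it is well defined up to isomorphism.
The stated rules then hold in $\cE$, by the relations in the $\cL_s$. Let
$\cH_W$ be the full subcategory of objects isomorphic to finite direct
sums of the $[\tau]\rho_w$. The rules show that it is closed under tensor
products. It is rigid because the generators are images of objects with
duals.

Every simple object of $\cM$ occurs in a product of the object $1$ with
objects of the various $\cL_u$. So a morphism of $\cE$ which vanishes at
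$1$ vanishes everywhere, and evaluation gives an injection
$$\Hom_\cE(X,Y)\hookrightarrow\Hom_\cM(X(1),Y(1))$$
which respects $*$. The functor $[\tau]\rho_w$ takes $1$ to the simple
object $[\tau]w$. Hence these functors have only scalar endomorphisms,
and there are no nonzero morphisms between different ones. Thus $\cH_W$
is a semisimple $C^*$-category with the stated simple objects.

Finally $d([\tau]\rho_w)=d^{\ell(w)}$, and (\ref{eq:dim}) is the product
formula for the Poincar\'e polynomial of $W$ \cite[3.15]{Humphreys90}.
\end{proof}

The fusion ring of $\cH_W$ is a Yokonuma-Hecke algebra
\cite{Yokonuma67}. That of $\cF_W$ is the Iwahori-Hecke algebra at
$q=\varphi^2$, with $T_s=\varphi\rho_s$. For instance $\cF_{A_3}$ has $24$
simple objects and dimension $60\varphi^6$, and the Haagerup category of
type $A_2$ has $54$ simple objects.

\begin{rem}
The infinite cases are also of interest. In the fusion algebra of
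$\cF_W$ the elements $h_s=(\varphi-\rho_s)/\sqrt5$ are projections, and
the braid relation reads $h_sh_th_s-h_s/5=h_th_sh_t-h_t/5$. So in an
irreducible $*$-representation of the pair, $h_s$ and $h_t$ are either
equal or at an angle with cosine $1/\sqrt5$. This gives
$h_sh_t+h_th_s\ge-(h_s+h_t)/\sqrt5$. In affine type $\tilde A_n$ with
$n\ge2$, the sum $h=\sum_sh_s$ therefore satisfies
$h^2\ge(1-2/\sqrt5)h$. The dimension character is thus isolated, and
$\cF_W$ has property (T) in the sense of Popa and Vaes \cite{PV15}.
\end{rem}

\section{Categories Generated by Fibonacci Objects}

Let $\cC$ be a unitary tensor category generated by finitely many
pairwise nonisomorphic Fibonacci objects $\rho_s$, $s\in S$. Each has
dimension $\varphi<2$, so it is simple, and it is self-dual. Each
generates a copy $\cF_s$ of $\cF$ \cite{Ostrik03}. For $s\ne t$, let
$m_{st}$ be the least $k$ for which the two alternating products of
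$\rho_s$ and $\rho_t$ of length $k$ are isomorphic, or $\infty$ if there
is none.

We use the theorem of Liu \cite{Liu15} that
\begin{equation}\label{eq:Liu}
m_{st}\in\{2,3,\infty\}.
\end{equation}
In the language of that article, a composition of two $A_4$ subfactors
has one of exactly four standard invariants. They correspond to these
three values and to the case $\rho_s\cong\rho_t$.

Let $W$ be the Coxeter group with matrix $(m_{st})$. By (C3), the product
$\rho_w$ along a reduced word for $w$ is well defined up to isomorphism.

\subsection{The fusion rules}

Left multiplication by $\rho_s$ is given on simple objects by a symmetric
matrix $R$ of nonnegative integers with $R^2=R+1$. The diagonal entries of
this equation say $\sum_YR_{XY}^2=R_{XX}+1$. So $R_{XX}\le1$, and each
row has exactly one nonzero entry off the diagonal, equal to $1$. The
remaining entries of the equation then show that the simple objects fall
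into pairs $\{Y,X\}$ with
$$\rho_sY\cong X,\qquad\rho_sX\cong Y\oplus X.$$
We call $Y$ short, $X$ long, and each the \emph{partner} of the other.
The same holds on the right.

\begin{lem}\label{lm:pairs}
Let $X$ be long for $s$ on the left, with partner $Y$, and long for $u$
on the right, with partner $Z$. Then $Y\cong Z$, or $Z$ is long for $s$
on the left.
\end{lem}

\begin{proof}
In the Grothendieck ring,
$$(\rho_s-1)Z=(\rho_s-1)X(\rho_u-1)=Y(\rho_u-1).$$
If $Z$ is short for $s$, it has coefficient $-1$ on the left side. The
only simple object which can have a negative coefficient on the right
side is $Y$.
\end{proof}

\begin{prop}\label{pr:Hecke}
The objects $\rho_w$, $w\in W$, are simple and pairwise nonisomorphic.
Thus $\cC$ has the fusion rules of $\cF_W$.
\end{prop}

\begin{proof}
The first statement is clear for elements of length at most one. Let
$k\ge2$ and assume it for lengths less than $k$.

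Let $x=szu$ have length $k$, with $\ell(z)=k-2$. Then $\rho_{zu}$ is long
for $u$ on the right, with partner $\rho_z$, and $\rho_z$ is short for $s$
on the left. If $\rho_{zu}$ were long for $s$, Lemma \ref{lm:pairs} would
give $\rho_{sz}\cong\rho_{zu}$. Then $sz=zu$ and $x=z$, which is absurd.
So $\rho_x=\rho_s\rho_{zu}$ is simple.

Now suppose $\rho_x\cong\rho_y$ with $x\ne y$. By dimension, $y$ also has
length $k$. The two have no common left or right descent, since otherwise
passing to partners would contradict the inductive hypothesis. Let $t$ be
any left descent of $y$ and $u$ any right descent of $x$. If $\rho_{xu}$
were long for $t$, then by the previous paragraph $t$ would be a left
descent of $xu$, and hence of $x$. So Lemma \ref{lm:pairs} gives $ty=xu$.
In particular $t$ and $u$ are unique. Symmetrically, $x$ has a unique
left descent $s$, $y$ has a unique right descent $v$, and $sx=yv$.

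Every reduced word for $y$ ends in $v$. Since $x=s(yv)$, deleting this
last letter and prefixing $s$ gives a reduced word for $x$. Likewise,
deleting the last letter of a reduced word for $x$ and prefixing $t$
gives one for $y$. Iterating, we find that $x$ and $y$ have the reduced
words $sts\cdots$ and $tst\cdots$ of length $k$. Since these are reduced,
$k\le m_{st}$. Since $\rho_x\cong\rho_y$, $k\ge m_{st}$. So $x=y$, a
contradiction.

Direct sums of the $\rho_w$ are closed under multiplication by the
generators, so there are no other simple objects.
\end{proof}

\subsection{Uniqueness}

Fix identifications of the $\cF_s$ with $\cF$. They provide isometries
$c_s:\one\to\rho_s\rho_s$ and $y_s:\rho_s\to\rho_s\rho_s$, and by (H3)
\begin{equation}\label{eq:Fmove}
1\otimes c_s-\varphi^{-1}c_s\otimes1=\varphi^{-1/2}(y_s\otimes1)y_s.
\end{equation}

\begin{lem}\label{lm:theta}
Suppose $X$ is simple and $\rho_sX\cong X\rho_u$ is simple. There is a
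unique isomorphism $\theta_X:\rho_sX\to X\rho_u$ such that
$$(\theta_X\otimes1)(1\otimes\theta_X)(y_s\otimes1)=(1\otimes y_u)\theta_X.$$
It also carries $c_s$ to $c_u$. It is natural with respect to
isomorphisms of $X$, and
$\theta_{XY}=(1\otimes\theta_Y)(\theta_X\otimes1)$ when all three are
defined.
\end{lem}

\begin{proof}
For any isomorphism $\theta_X$, the two sides are nonzero vectors in the
one-dimensional space $\Hom(\rho_sX,X\rho_u\rho_u)$. One side is quadratic
in $\theta_X$ and the other is linear, so exactly one rescaling makes
them equal. This $\theta_X$ carries $c_s$ to a multiple of $c_u$, and
comparing (\ref{eq:Fmove}) for $s$ and for $u$ shows that the multiple is
$1$. The other statements follow from uniqueness.
\end{proof}

Choose representatives $\rho_w$, and choose \emph{ascent isomorphisms}
$\rho_s\rho_w\to\rho_{sw}$ and $\rho_w\rho_u\to\rho_{wu}$ whenever the
length increases. These identify $\cC$ with the category $\cM$ of Section
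1, for $G=0$, as a left $\cF_s$-module and as a right $\cF_u$-module for
all $s$ and $u$. We compare the bimodule structures on the double coset
with shortest element $w$.

A square is the image of $\cF\boxtimes\cF$ under
$a\boxtimes b\mapsto a\rho_wb$. The two composite ascents
$\rho_s\rho_w\rho_u\to\rho_{swu}$ differ by a scalar $\lambda$. Rule (R1)
then holds with coefficient $\lambda^{\epsilon\epsilon'}$, where
$\epsilon,\epsilon'\in\{1,0,-1\}$ are the changes in length along the two
steps. For a bigon, suppose the composite
$\rho_s\rho_w\to\rho_{sw}\leftarrow\rho_w\rho_u$ is $\theta_{\rho_w}$. Then
by Lemma \ref{lm:theta}, $a\mapsto a\rho_w$ identifies the bigon with the
regular bimodule, as in Lemma \ref{lm:bimodule}. So we want ascent
isomorphisms for which every square commutes and every bigon gives
$\theta$.

For $m_{st}<\infty$, let $X$ be the alternating product of length
$m_{st}-1$ beginning with $\rho_t$. Then $\beta_{st}=\theta_X$ is an
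isomorphism $\rho_s\rho_t\cdots\to\rho_t\rho_s\cdots$ between the two
sides of the braid relation.

\begin{lem}\label{lm:inverse}
$\beta_{ts}=\beta_{st}^{-1}$.
\end{lem}

\begin{proof}
Let $m_{st}=2$. Applying $\beta_{st}$ twice gives an isomorphism
$\rho_s(\rho_t\rho_t)\to(\rho_t\rho_t)\rho_s$ compatible with $y_s$. It
respects the decomposition $\rho_t\rho_t\cong\one\oplus\rho_t$, because
$\rho_s\not\cong\rho_s\rho_t$. By uniqueness it restricts to $\beta_{st}$
on the second summand. This says that $\beta_{st}^{-1}$ is compatible
with $y_t$, so it equals $\beta_{ts}$.

Let $m_{st}=3$, and work in the subcategory generated by $\rho_s$ and
$\rho_t$. Take $\rho_{w_0}=\rho_s\rho_t\rho_s$, and take all ascents to be
identities except the two with source $\rho_t\rho_s\rho_t$. For the left
one take $\beta_{ts}$ and for the right one $\beta_{st}^{-1}$. Then every
bigon gives $\theta$. Every square commutes except possibly
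$\langle t\rangle s\langle t\rangle$, whose scalar $\lambda$ is
$(\beta_{ts}\beta_{st})^{\pm1}$.

Left multiplication by $\rho_s\rho_t\rho_s$ and by $\rho_t\rho_s\rho_t$
are isomorphic right module functors. So, in the notation of Proposition
\ref{pr:braid}, $\Psi_{sts}=\Psi_{tst}$ for the modified rules. Evaluate
this at the endpoint $st$, where the right paths are $LLD$ along $sts$
and $LDL$ along $tst$. In computing each of $\Phi_{sts,sts}$,
$\Phi_{sts,tst}$ and $\Phi_{tst,sts}$, two steps $U$ meet in the
exceptional square exactly once, and every other meeting there involves a
step $L$. In computing $\Phi_{tst,tst}$, every meeting there involves a
step $L$. So the four coefficients are $\lambda,\lambda,\lambda$ and $1$.
Thus $\Psi_{sts}=1$ and $\Psi_{tst}=\lambda^{-1}$, whence $\lambda=1$.
\end{proof}

Each braid move $I\to I'$ between reduced words now gives an isomorphism
$\rho_I\to\rho_{I'}$, and the opposite move gives its inverse.

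\begin{lem}\label{lm:coherent}
Any two sequences of braid moves from $I$ to $I'$ give the same
isomorphism. If $sI$ and $Iu$ are reduced words for the same element, the
isomorphism between them is $\theta_{\rho_I}$.
\end{lem}

\begin{proof}
We induct on the length of the element $w$. Fix a left descent $s$ of
$w$. By the exchange condition, each reduced word for $w$ is uniquely
$I=I_1uI_2$, where the product $x$ of $I_1$ satisfies $x\alpha_u=\alpha_s$.
Call this letter $u$ \emph{marked}. Then $\bar I=I_1I_2$ is a reduced
word for $sw$, and we put
$$\Theta_I=\theta_{\rho_{I_1}}\otimes1:\rho_s\rho_{\bar I}\to\rho_I.$$

If a braid move does not involve the marked letter, then by naturality
$\Theta$ carries it to the same move on $\bar I$. Suppose it does involve
the marked letter. That letter is not in the middle of a block of three,
since the root attached to a middle letter is a sum of two positive
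roots, while $\alpha_s$ is simple. So the move carries the marked letter
from one end of the block to the other, and leaves $\bar I$ unchanged. By
Lemma \ref{lm:inverse} we may assume it goes from left to right, so that
it is $\theta$ for the rest of the block. By the product rule in Lemma
\ref{lm:theta}, $\Theta$ carries it to the identity.

Thus a closed sequence of moves for $w$ is conjugate to one for $sw$, and
gives the identity. For the last statement, the same argument shows that
the isomorphism is $\Theta_{Iu}\Theta_{sI}^{-1}=\theta_{\rho_I}$.
\end{proof}

\begin{thm}\label{th:class}
The assignment $W\mapsto\cF_W$ is a bijection from isomorphism classes of
Coxeter systems of finite rank with all $m_{st}\in\{2,3,\infty\}$ to
monoidal equivalence classes of unitary tensor categories generated by
finitely many Fibonacci objects. In particular, the unitary fusion
categories generated by Fibonacci objects correspond bijectively to
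finite disjoint unions of ADE diagrams.
\end{thm}

\begin{proof}
The categories exist by Theorem \ref{th:exist}. The only objects of
dimension $\varphi$ in $\cF_W$ are the $\rho_s$, so $\cF_W$ determines the
Coxeter matrix.

Given $\cC$, define $W$ as above. It is of the stated kind by
(\ref{eq:Liu}). Represent each $\rho_w$ by a reduced word, and take the
ascent isomorphisms given by braid moves. By Lemma \ref{lm:coherent}
every square commutes and every bigon gives $\theta$. So $\cC$ is
identified with $\cM$ as an $(\cF_s,\cF_u)$-bimodule for all $s$ and $u$
at once. Left multiplication is then a monoidal functor $\cC\to\cE$
taking $\rho_s$ to $\rho_s$. By Proposition \ref{pr:Hecke} it induces a
bijection between the simple objects of $\cC$ and those of $\cF_W$, so it
is an equivalence onto $\cF_W$.

Finally, $\cF_W$ is a fusion category exactly when $W$ is finite.
\end{proof}

\section{The Three-Manifold Invariants}

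In this section $W$ is finite and irreducible, of rank at least two. The
Drinfel'd center $\cZ_W$ of $\cF_W$ is a unitary modular category of
dimension $(\dim\cF_W)^2$ \cite{Muger03}. Its Reshetikhin-Turaev
invariant equals the Turaev-Viro invariant of $\cF_W$ \cite{TV17}, and we
denote it $Z_W$. For example
$$Z_W(S^3)^{-1}=\dim\cF_W=\varphi^{-r}\prod_{i=1}^r(\varphi^{2e_i}-1).$$

\subsection{The modular categories}

A tensor functor $\cD\to\cB$ between unitary fusion categories is
\emph{dominant} if every simple object of $\cB$ is a summand of an object
in the image. In that case $\dim\cD/\dim\cB$ is an algebraic integer, it
is at least $1$, and it equals $1$ only for an equivalence
\cite[Sections 6.2 and 6.3]{EGNO15}.

\begin{prop}\label{pr:center}\mbox{}
\begin{enumerate}
\item[(a)] Every simple object of $\cZ_W$ other than $\one$ has dimension
$a+b\varphi$ with integers $a\ge0$ and $b>0$.
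\item[(b)] $\cZ_W$ has no fusion subcategories other than $\Vect$ and
itself.
\item[(c)] Each prime $p$ divides $\dim\cZ_W$ in $\Z[\varphi]$ for all but
finitely many $W$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The underlying object is a sum of objects $\rho_w$, and
$\varphi^{\ell(w)}$ has the stated form for $w\ne1$. So it suffices to
show that a half-braiding on a multiple of $\one$ is trivial. Its
component at $\rho_s$ is an invertible matrix $B$, and naturality with
respect to $y_s$ gives $B^2=B$. Hence $B=1$.

(b) Let $X\ne\one$ be simple in $\cZ_W$. Let $S'$ be the set of letters
occurring in the $w$ for which $\rho_w$ is a summand of $X$. It is nonempty
by (a). If $S'\neq S$, choose $s\notin S'$ adjacent to a letter $t$ of
such a $w$. From $\rho_sX\cong X\rho_s$ we get $sw=w's$, where $w'$ does
not involve $s$. But braid moves applied to a word with a single $s$, in
first place, can only move that $s$ past letters commuting with it. So it
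never passes $t$, a contradiction. Thus $S'=S$.

A fusion subcategory of $\cF_W$ containing $\rho_{sz}$, with
$\ell(sz)>\ell(z)$, contains $\rho_s\subset\rho_{sz}\rho_{sz}^*$, and
hence $\rho_z$. So the summands of $X$ generate $\cF_W$. It follows that
for every nontrivial fusion subcategory $\cD\subset\cZ_W$ the forgetful
functor $\cD\to\cF_W$ is dominant.

If $\cD$ is also proper, its centralizer $\cD'$ is nontrivial, since
$\dim\cD\dim\cD'=(\dim\cF_W)^2$ \cite[Section 8.21]{EGNO15}. Both factors
are at least $\dim\cF_W$, so $\cD\to\cF_W$ is an equivalence. This is
impossible, because $\cD$ is braided and the fusion rules of $\cF_W$ are
not commutative.

(c) Let $j\ge2$ be such that $\varphi^{2j}=1$ in $\Z[\varphi]/p$. For large
$n$, both $A_n$ and $D_n$ have $2j$ among their degrees.
\end{proof}

\subsection{Comparison with Chern-Simons theory}

Let $\cC(\g,k)$ be the fusion category of the Weyl alcove of a simple Lie
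algebra $\g$ at level $k$.

\begin{defn}\label{df:CS}
A unitary modular category $\cB$ is of \emph{Chern-Simons type} if either
\begin{enumerate}
\item[(a)] it receives a dominant tensor functor from a fusion
subcategory of a product
$\cP\boxtimes\cC(\g_1,k_1)\boxtimes\cdots\boxtimes\cC(\g_n,k_n)$, where all
simple objects of $\cP$ are invertible, or
\item[(b)] it contains the representation category of a nontrivial finite
group.
\end{enumerate}
\end{defn}

The definition is deliberately generous. Case (a) covers every connected
compact gauge group at every level, including the modular quotients of
closed subsets of the alcove considered in \cite{Sawin02}. Case (b)
covers every disconnected gauge group, since the category then contains
the representations of the group of components.

We need two facts about the alcove. The first is due to Sawin
\cite{Sawin06}. Unless $k=2$ and $\g$ is orthogonal or of type $E$, a
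fusion subcategory of $\cC(\g,k)$ with a noninvertible simple object
contains all simple objects whose weights lie in the root lattice. The
second is the following lemma, of which much more precise versions appear
in \cite{GS24}. Let $V$ be the defining representation if $\g$ is
classical, and the adjoint representation otherwise.

\begin{lem}\label{lm:finite}
Apart from $\mathfrak{sl}_n$ at level $1$ and $\mathfrak{so}_n$ at levels
$1$ and $2$, there are only finitely many pairs $(\g,k)$ with $V$ in the
alcove and $d(V)^2\in\Q(\sqrt5)$.
\end{lem}

\begin{proof}
For fixed $\g$, $d(V)^2$ is a fixed nonconstant Laurent polynomial, with
integer coefficients, in a root of unity whose order grows with $k$. The
hypothesis bounds the degree of that root of unity, and so bounds $k$.
This disposes of the exceptional algebras.

Write $[M]=\sin(M\pi/l)/\sin(\pi/l)$. For $\mathfrak{sl}_n$,
$\mathfrak{so}_n$ and $\mathfrak{sp}_{2n}$, the dimension of $V$ is $[n]$,
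$[n-1]+1$ and $[2n+1]-1$, where $l$ is $k+n$, $k+n-2$ and $2(k+n+1)$
respectively. So we obtain a number $[M]$ of degree at most $4$ over
$\Q$, with $2\le M\le l-2$, and it suffices to bound $l$. By symmetry
assume $M\le l/2$. For $M=2$ or $3$ the argument just given applies.

For $M\ge4$ and $l$ large we have $[M]\ge[4]>3$. The conjugates of $[M]$
are $\sin(aM\pi/l)/\sin(a\pi/l)$ for units $a$ modulo $2l$. At least a
quarter of these equal $[M]$, so at least a quarter of the units satisfy
$|\sin(a\pi/l)|<1/3$. But the units become equidistributed as $l$ grows,
so this proportion tends to $(2/\pi)\arcsin(1/3)<1/4$.
\end{proof}

\begin{thm}\label{th:CS}
For all but finitely many irreducible simply-laced Weyl groups $W$, no
modular category of Chern-Simons type has a Reshetikhin-Turaev invariant
which agrees with $Z_W$ on $\Sigma\times S^1$ for all closed oriented
surfaces $\Sigma$. In particular $\cZ_W$ is not of Chern-Simons type.
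\end{thm}

\begin{proof}
Suppose $\cB$ is such a category. By the Verlinde formula its invariant
in genus $g$ is $\sum_X(\dim\cB/d(X)^2)^{g-1}$. These power sums determine
the numbers $\dim\cB/d(X)^2$, the largest of which is $\dim\cB$. So $\cB$
and $\cZ_W$ have the same list of quantum dimensions. By Proposition
\ref{pr:center}(a), all dimensions in $\cB$ lie in $\Z[\varphi]$, and an
object of rational dimension is a multiple of $\one$. This excludes case
(b) of Definition \ref{df:CS}. Let $\cD\to\cB$ be a dominant functor as
in case (a). It preserves dimensions, so those of $\cD$ also lie in
$\Z[\varphi]$.

Write $\cD_\ad$ for the subcategory generated by the $XX^*$ with $X$
simple. Since $\cB$ is modular and has no nontrivial invertible objects,
$\cB_\ad=\cB$ \cite[Section 8.22]{EGNO15}. Hence $\cD_\ad\to\cB$ is still
dominant. Let $\cD_i\subset\cC(\g_i,k_i)$ be spanned by the $i$th
components $X_i$ of the simple objects $X$ of $\cD$. Then $XX^*$ contains
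$X_iX_i^*$, placed in the $i$th factor with units elsewhere. Therefore
$$\cD_\ad=(\cD_1)_\ad\boxtimes\cdots\boxtimes(\cD_n)_\ad.$$

If $d(X)^2$ is an integer for every simple $X$ in $\cD_i$, then
$(\cD_i)_\ad$ is sent to multiples of $\one$, and this factor can be
dropped without losing dominance. This removes all factors coming from
the two series excepted in Lemma \ref{lm:finite}. Each remaining factor
has a noninvertible simple object. By Sawin's theorem it contains $VV^*$,
apart from finitely many exceptional algebras at small levels. By Lemma
\ref{lm:finite}, the remaining factors therefore belong to a finite list
of categories, independent of $W$ and $\cB$.

Choose a prime $p$ which does not divide the norm of the dimension of any
category on this list. Since $\dim\cB$ divides a product of these
dimensions, $p$ does not divide $\dim\cB=\dim\cZ_W$. By Proposition
\ref{pr:center}(c), this happens for only finitely many $W$.
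\end{proof}

\begin{rem}
The other source of invariants in \cite{Sawin02} is more easily excluded.
A semisimple Hopf algebra gives a modular category with integer
dimensions, which Proposition \ref{pr:center}(a) and the Verlinde formula
distinguish from $\cZ_W$. The Hennings invariant of a nonsemisimple one
vanishes on $S^2\times S^1$, where $Z_W$ is $1$.
\end{rem}

\begin{rem}
Theorem \ref{th:CS} does not rule out obtaining $\cZ_W$ from some
exceptional conformal extension or coset. Also $\cZ_W$ is a Drinfel'd
center, so it says nothing about whether every unitary modular category
is Witt equivalent to a Chern-Simons theory.
\end{rem}

\begin{rem}
We have not computed the modular data of the centers of the $\cH_W$, nor
treated groups $G$ of even order. The first even case is the
$\mathrm{SO}(3)$ category at $\mathrm{SU}(2)$ level $6$, where
$\rho\rho=\one\oplus\rho\oplus\mu\rho$ and $\mu$ is the odd degenerate
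object of \cite{Sawin02}. Extending Theorem \ref{th:exist} to this case
would be a natural way to look for new spin theories.
\end{rem}

\end{document}
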